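# The uniform Evans condition for weak multidimensional shock layers with physical dissipation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the uniform Evans stability condition, in every dimension $d\ge2$, for weak extreme shocks of symmetric systems with degenerate viscosity, relaxation, or both. This settles the small-amplitude problem posed by Humpherys, Lyng and Zumbrun. For the Navier–Stokes–Fourier equations with a general equation of state, it gives nonlinear stability in $\mathbb R^d$ and the inviscid limit for weak curved shocks, with no spectral hypothesis. We also prove multidimensional spectral stability of weak fast magnetohydrodynamic shocks and of weak hard-sphere Boltzmann shocks.

## 1. The problem and previous results

Let $\bar w(x)$, with $x=x_1-\sigma t$, be a planar shock layer. Its linear perturbations $e^{\lambda t+i\eta\cdot x_\perp}v(x)$ are indexed by

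$$\zeta=(\lambda,\eta)\in\Omega:=\{(\lambda,\eta)\in\mathbb C\times\mathbb R^{d-1}:\operatorname{Re}\lambda\ge0\}\setminus\{0\}.$$

The Evans function $D(\zeta)$ vanishes exactly when there is a nonzero decaying $v$. The *uniform Evans condition* is

$$D(\zeta)\neq0\ \text{ on }\Omega,\qquad |D(\zeta)|\ge c_0|\zeta|\ \text{ near }\zeta=0.\tag{E}$$

It is the main hypothesis in the nonlinear stability theorems of Zumbrun [Z] and Nguyen [N], and in the inviscid limit theorem for curved shocks of Guès, Métivier, Williams and Zumbrun [GMWZ].

The best previous results for weak shocks are as follows.

- In one dimension, spectral stability is known for physical viscosity and for relaxation [HZ, PlZ]. Multidimensional inviscid stability is due to Métivier [M].
- Freistühler and Szmolyan [FS1] proved (E) for artificial, Laplacian viscosity.
- Humpherys, Lyng and Zumbrun checked (E) numerically for monatomic and diatomic ideal gases at Mach numbers at least $1.035$. They list the small-amplitude Navier–Stokes case as open [HLZ, §1.2], although it had been asserted earlier in the abstract of [GMWZ].
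- Energy methods give nonlinear stability with periodic transverse variables, for isentropic Navier–Stokes [WW], a relaxed version of it [GH], and the Boltzmann equation [DX].
- Huang and Xu [HX] recently proved nonlinear stability in the whole space $\mathbb R^3$, for an ideal polytropic gas with constant transport coefficients. Their perturbations lie in $H^3\cap\dot H^{-1}$ and decay like $t^{-1/4}$. Wang [W] lowered the regularity and obtained the inviscid limit for planar shocks. These two papers use a multiplier built for that system and bypass (E).

We prove (E) for a general class of systems. To my knowledge, this is its first proof for a physical viscosity with $d\ge2$. Beyond [HX, W], the results cover general equations of state, dimension two, curved fronts, magnetohydrodynamics, relaxation systems, and the Boltzmann equation at all transverse wave numbers.

**Method.** Freistühler and Zhou [FZ] obtain decay near a constant state, uniformly in a singular parameter. They split off the strongly damped modes by a Riccati transformation, introduce polar coordinates in the competing small parameters, and factor the remaining degeneracy out of each corner.

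We carry out this scheme along a shock profile of amplitude $\varepsilon$, giving $(\varepsilon,\lambda,\eta)$ the weights $(1,2,\frac32)$. Every system then has the same limit, the linearized Khokhlov–Zabolotskaya–Kuznetsov equation of nonlinear acoustics. One corner needs a second blow-up. Slow–fast reduction and rescaling of Evans functions go back to [PlZ, FS1].

## 2. Results

Consider, for $w$ near $0\in\mathbb R^N$ and with smooth coefficients,

$$\partial_t\Phi^0(w)+\sum_{j=1}^d\partial_j\Phi^j(w)=\sum_{j,k=1}^d\partial_j\big(B^{jk}(w)\partial_kw\big)+Q(w).\tag{1}$$

Put $A^j=d\Phi^j$, $A(\xi)=\sum_{j\ge1}\xi_jA^j$, $B(\xi)=\sum\xi_j\xi_kB^{jk}$ and $L=-dQ(0)$. Coefficients are evaluated at $w=0$ unless stated otherwise.

Let $P$ and $\Pi$ be orthogonal projections, onto the parabolic and the conserved components respectively. Set $E=\operatorname{ran}\Pi$ and $n=\dim E\ge2$. Viscous conservation laws have $\Pi=I$, and relaxation systems have $P=0$.

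**(H1)** $A^0(w)$ is symmetric positive definite. The matrices $A^j(0)$ and $(I-P)A^j(w)(I-P)$ are symmetric. We have $B^{jk}(w)=PB^{jk}(w)P$, and $B(\xi)$ is symmetric and positive definite on $\operatorname{ran}P$ for $\xi\ne0$. Finally, $\Pi Q=0$, $Q|_E=0$, and $L$ is symmetric and positive definite on $E^\perp$.

**(H2)** At every $w\in E$ near $0$ and every real $\xi\neq0$, all roots of $\det(\lambda A^0+iA(\xi)+B(\xi)-dQ)=0$ have $\operatorname{Re}\lambda<0$.

For symmetric dissipative systems, (H2) is the Shizuta–Kawashima condition. The *characteristic speeds* at $w\in E$ are the eigenvalues of $\Pi A(w,\xi)|_E$ relative to $\Pi A^0(w)|_E$.

**(H3)** The smallest speed $c(w,\xi)$ is simple at $(0,e_1)$, with eigenvector $r$. It is genuinely nonlinear: $\gamma:=r\cdot\nabla_wc(0,e_1)\ne0$. The Hessian of $\eta\mapsto c(0,(1,\eta))$ at $\eta=0$ is nonsingular.

**(H4)** $(I-P)(A^1-c(0,e_1)A^0)$ is invertible on $\ker P$.

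The largest speed is covered by reflection. For intermediate speeds, even uniform inviscid stability can fail at arbitrarily small amplitude [FS2].

We pass to a moving frame in which $\nabla_\xi c(0,e_1)=0$, and hence $c(0,e_1)=0$. For small $\varepsilon>0$ there is a Lax profile $\bar w$ with left state $w_-=0$, speed $\sigma=-\varepsilon$, and amplitude comparable to $\varepsilon$ (§4.2). With coefficients evaluated at $\bar w(x)$, its eigenvalue equations are

$$\begin{aligned}
\psi&=(\tilde A^1-\sigma A^0)v-B^{11}v'-i\sum\eta_kB^{1k}v,\\
\psi'&=dQ\,v-\Big(\lambda A^0+i\sum\eta_j\tilde A^j+\sum\eta_j\eta_kB^{jk}\Big)v+i\sum\eta_jB^{j1}v'.
\end{aligned}\tag{2}$$

Here the sums run over $j,k\ge2$, and $\tilde A^jv=A^jv-(dB^{j1}v)\bar w'$.

By (H4), $(I-P)\psi$ and $Pv$ determine $v$. Thus (2) is an ODE $W'=\mathbb AW$ for $W=(\psi,Pv)$. We define $|D(\zeta)|$ as the modulus of the determinant formed, at $x=0$, from orthonormal bases of the solutions decaying at $-\infty$ and at $+\infty$.

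Throughout, we write

$$\rho=|\zeta|,\qquad s=\max\{\varepsilon,|\lambda|^{1/2},|\eta|^{2/3}\},\qquad \delta=\max\{|\lambda|/s^2,\ |\eta|/s^{3/2}\}.\tag{3}$$

**Theorem 1.** *Assume (H1)–(H4). There are $\varepsilon_0,\rho_0,c_0>0$ such that, for $0<\varepsilon\le\varepsilon_0$, the function $D$ has no zero in $\Omega$, and*

$$|D(\zeta)|\ge c_0\,s\delta\ge\tfrac12c_0|\zeta|\qquad(\zeta\in\Omega,\ |\zeta|\le\rho_0).$$

*In particular, (E) holds. The constants are locally uniform in any further smooth parameters.*

For the applications, consider a fluid with a smooth complete equation of state satisfying $p_\varrho>0$ and $e_T>0$, where $\varrho$ is density and $T$ is temperature. The shear viscosity and heat conductivity are positive, and the bulk viscosity is nonnegative. All three may depend smoothly on $(\varrho,T)$. Near the states considered, the acoustic field, or the fast field in (c), is assumed genuinely nonlinear.

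**Corollary 2.**

*(a) Weak Navier–Stokes–Fourier shock layers $\bar U$ satisfy (E) in every dimension $d\ge2$. Initial perturbations $U_0$ that are small in $L^1\cap H^k(\mathbb R^d)$, with $k\ge[\frac{d-1}2]+4$, give global solutions satisfying, in the shock frame,*

$$\|U(t)-\bar U\|_{L^p}\le C(1+t)^{-\frac{d-1}2(1-\frac1p)}\|U_0\|_{L^1\cap H^k},\qquad 2\le p\le\infty.$$

*(b) Take a piecewise smooth Euler solution on $[0,T_0]$ with one curved Lax shock, in the setting of [GMWZ]. If its jump is everywhere sufficiently small, it is the $L^2_{\rm loc}$ limit of exact Navier–Stokes–Fourier solutions as the transport coefficients are scaled to zero.*

*(c) In viscous, resistive, heat-conducting magnetohydrodynamics, weak fast shocks near a state with simple fast speed have no divergence-free eigenmode with $\zeta\in\Omega$.*

*(d) Weak shocks of Ruggeri's relaxed Navier–Stokes–Fourier system satisfy (E), for each sufficiently small fixed common scale of the relaxation times.*

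For the Boltzmann equation, write $\omega\in\mathbb R^3$ for the velocity. Fix a Maxwellian $\mathcal M$ with temperature $T$ and sonic bulk velocity $\sqrt{5T/3}\,e_1$. Put $\|f\|_{\mathcal M}^2=\int\langle\omega\rangle|f|^2\mathcal M^{-1}d\omega$.

**Theorem 3.** *For each $C_1$ there is $\varepsilon_0>0$ with the following property. Let $\bar{\mathcal F}(x,\omega)$ be a steady solution of the hard-sphere Boltzmann equation connecting Maxwellians $\mathcal M_\pm$ whose temperatures exceed $T$. Suppose that*

$$0<\varepsilon:=\|\mathcal M_+-\mathcal M_-\|_{\mathcal M}\le\varepsilon_0,\qquad \sup_x\|\partial_x^k(\bar{\mathcal F}-\mathcal M)\|_{\mathcal M}\le C_1\varepsilon\quad(k=0,1,2).$$

*Then the linearized equation has no nonzero solution $e^{\lambda t+i\eta\cdot x_\perp}f(x,\omega)$ with $\zeta\in\Omega$ and $\int\|f\|_{\mathcal M}^2\,dx<\infty$.*

The weak Boltzmann profiles of [MZ, PoZ] all have this form after applying symmetries of the equation (§7). For magnetohydrodynamics, relaxation and Boltzmann we claim spectral stability only.

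## 3. The reduced problem

Both theorems reduce to an ODE $Y'=M(x,\zeta)Y$ for

$$Y=(u,F),\qquad F=(F_1,G)\in\mathbb C\times\mathbb C^{n-1}.$$

Here $u$ is the amplitude of the principal mode and $F$ is the linearized conserved flux.

Fix $C_0\ge1$ and a linear map $b:\mathbb R^{d-1}\to\mathbb R^{n-1}$ with $C_0^{-1}|\eta|\le|b(\eta)|\le C_0|\eta|$. Assume the following for $\zeta\in\Omega$ with $\rho\le1/C_0$, all implied constants being at most $C_0$.

**(R1)** $M$ is continuous in $x$, and

$$\begin{aligned}
u'&=-\varepsilon\tanh(\varepsilon x/2)\,u-F_1+O(\varepsilon^2|u|+\varepsilon|F|+\rho|Y|),\\
F_1'&=-\lambda u-ib(\eta)\cdot G+O(\rho|F_1|+\rho(\varepsilon+\rho)|Y|),\\
G'&=-ib(\eta)u+O(\rho|F|+\rho(\varepsilon+\rho)|Y|).
\end{aligned}$$

**(R2)** $M$ has limits $M^\pm(\zeta)$ at $\pm\infty$, continuous in $\zeta$. For $\pm x\ge0$, the first row of $M-M^\pm$ is $O(\varepsilon e^{-\varepsilon|x|/C_0})$, and the other rows are $O(\rho\varepsilon e^{-\varepsilon|x|/C_0})$.

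**(R3)** Each of $M^\pm$ has one eigenvalue with positive real part and $n$ with negative real part.

The values at $x=0$ of solutions decaying at $-\infty$ form a line $S^-$. Those of solutions decaying at $+\infty$ form a hyperplane $S^+$. Let $\angle$ be the distance from a unit vector of $S^-$ to $S^+$. A linear change of coordinates alters $\angle$ by at most a factor equal to its condition number.

**Proposition 4.** *There are $s_0,c_0>0$, depending only on $n,d,C_0$, such that for $s\le s_0$ we have $\angle\ge c_0\delta$ in the coordinates*

$$y=(u,f,g)=(u,\ F_1/s,\ G/\sqrt s).$$

*Consequently $\angle\ge c_0s\delta$ in the coordinates $Y$.*

**Proof.** Put $X=sx$, $\alpha=\varepsilon/s$, $\Lambda=\lambda/s^2$ and $\beta=b(\eta)/s^{3/2}$. Then

$$\max(\alpha,\delta)=1,\qquad |\Lambda|+|\beta|\asymp\delta,\qquad \rho\le2s^{3/2}\delta.$$

With a dot for $d/dX$ and $a(X)=-\alpha\tanh(\alpha X/2)$, (R1) becomes

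$$\begin{aligned}
\dot u&=au-f+O(\sqrt s\,|y|),\\
\dot f&=-\Lambda u-i\beta\cdot g+O(\sqrt s\,\delta|y|),\\
\dot g&=-i\beta u+O(\sqrt s\,\delta|y|).
\end{aligned}\tag{4}$$

If the proposition fails, there is a sequence of systems and frequencies with $s\to0$ and $\angle/\delta\to0$. We pass to subsequences freely, so that $\alpha,\delta,\Lambda,\beta$ converge.

We use the roughness theorem [C]: an exponential dichotomy on a half-line persists under uniformly small perturbations, and its decaying subspace varies continuously.

### Case 1: $\delta$ has a positive limit

The coefficients of (4) converge uniformly on $\mathbb R$ to those of

$$\dot u=au-f,\qquad \dot f=-\Lambda u-i\beta\cdot g,\qquad \dot g=-i\beta u,\tag{5}$$

where $\operatorname{Re}\Lambda\ge0$, $(\Lambda,\beta)\ne0$ and $\alpha\in[0,1]$. For constant real $a$, the characteristic polynomial is $\kappa^{n-2}\pi(\kappa)$, with

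$$\pi(\kappa)=\kappa^3-a\kappa^2-\Lambda\kappa-|\beta|^2.$$

For real $k\ne0$ we have $\operatorname{Re}\big(\pi(ik)/ik\big)=-k^2-\operatorname{Re}\Lambda<0$. If $\beta\neq0$, then $\pi$ has no imaginary root, and deforming $(a,\Lambda)$ to $(0,0)$ shows that exactly one root has positive real part. If $\beta=0$, the same holds for $\kappa^2-a\kappa-\Lambda$, by deforming to $(0,1)$.

Choose $\theta>0$ below the real parts of the unstable roots at both ends. The equation for $e^{-\theta X}y$ has dichotomies on both half-lines, with decaying subspaces of dimensions $1$ and $n$. By roughness, this also holds far along the sequence, and the subspaces converge. Along the sequence they equal $S^-$ and $S^+$, by inclusion and (R3). Since $\angle\to0$, system (5) has a solution $y\neq0$ with $|y|\le Ce^{\theta X}$ on $\mathbb R$.

The component of $g$ orthogonal to $\beta$ is constant, so it vanishes. (If $\beta=0$, this means $g=0$.) The remaining system has hyperbolic limits at $\pm\infty$, with unstable exponents above $\theta$. Hence $y$ decays exponentially at both ends.

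The third equation of (5), or the second if $\beta=0$, gives $\int u=0$. So $U=\int_{-\infty}^Xu$ decays exponentially, and

$$g=-i\beta U,\qquad f=-\Lambda U-V,\qquad V:=|\beta|^2\int_{-\infty}^XU.$$

The function $V$ decays because $f$ and $U$ do, so $\operatorname{Re}\int V\bar U=0$. The first equation of (5) reads $\ddot U=a\dot U+\Lambda U+V$. As in Goodman's integrated estimate [G], multiply by $\bar U$ and take real parts:

$$\int|\dot U|^2+\frac12\int(-\dot a)|U|^2+\operatorname{Re}\Lambda\int|U|^2=0.$$

Since $\dot a\le0$, we get $U=0$ and hence $y=0$, a contradiction.

### Case 2: $\delta\to0$

Now $s=\varepsilon$ and $\alpha=1$ eventually. The limit of (4) has the translational eigenfunction, so we blow up again. Let $(\Lambda,\beta)/\delta\to(\hat\Lambda,\hat\beta)\ne0$, and set

$$p=(f,g)/\delta,\qquad q=(\hat\Lambda,i\hat\beta)^T\in\mathbb C^n.$$

The change from $y$ to $(u,p)$ has condition number $1/\delta$. It therefore suffices to show that $\angle$ stays bounded below in the coordinates $(u,p)$.

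Let $\mathsf M(X)$ be the coefficient matrix in these coordinates. By (4), it converges uniformly to that of

$$\dot u=-\tanh(X/2)\,u,\qquad \dot p=-qu.\tag{6}$$

By (R2), $|\mathsf M(X)-\mathsf M^\pm|\le Ce^{-|X|/C_0}$ for $\pm X\ge0$, uniformly along the sequence.

*Step 1: the line $S^-$.* At $-\infty$, system (6) has eigenvalues $1,0,\dots,0$. Roughness with $\theta=\frac12$ shows that $S^-$ converges to the line through $y_-(0)$, where

$$y_-(X)=\big(\operatorname{sech}^2(X/2),\ -2(1+\tanh(X/2))\,q\big).$$

Note that $y_-(+\infty)=(0,-4q)$.

*Step 2: the unstable eigenvalue at $+\infty$.* By (4),

$$\mathsf M^+=\begin{pmatrix}-1+o(1)&\delta(-e_1^T+o(1))\\-q+o(1)&\delta(K_0+o(1))\end{pmatrix},\qquad K_0=\begin{pmatrix}0&-i\hat\beta^T\\0&0\end{pmatrix}.\tag{7}$$

Taking a Schur complement gives, locally uniformly in $\tau$,

$$\det(\mathsf M^+-\delta\tau)=-\delta^n\big(\det(K-\tau)+o(1)\big),\qquad K=K_0+qe_1^T=\begin{pmatrix}\hat\Lambda&-i\hat\beta^T\\i\hat\beta&0\end{pmatrix}.$$

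By Rouché's theorem, $n$ eigenvalues of $\mathsf M^+/\delta$ converge to those of $K$, which are the roots of $\tau^{n-2}(\tau^2-\hat\Lambda\tau-|\hat\beta|^2)$. The remaining eigenvalue of $\mathsf M^+$ tends to $-1$.

Let $\kappa$ be the unique unstable eigenvalue of $\mathsf M^+$, and let $\kappa/\delta\to\tau$. We claim that $\tau\ne0$. This needs an argument because the whole spectrum of $K$ may be imaginary.

Keep $\varepsilon$, $\eta$ and the scaling factor $\delta$ fixed, and replace $\lambda$ by $(1-t)\lambda+t\varepsilon^2\delta$ for $0\le t\le1$. This path stays in $\Omega$. Formula (7) holds uniformly in $t$, with $\hat\Lambda$ replaced by $\hat\Lambda_t=(1-t)\hat\Lambda+t$.

Along the path, the nonzero eigenvalues of $K$ have modulus at least some $2c_1>0$:

- If $\hat\beta\ne0$, they are two bounded numbers with product $-|\hat\beta|^2$.
- If $\hat\beta=0$, the only one is $\hat\Lambda_t$, and $|\hat\Lambda_t|\ge1/\sqrt2$.

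Far along the sequence, the continuous function $t\mapsto|\kappa(t)|/\delta$ therefore never equals $c_1$. At $t=1$ the matrix $K$ has a positive eigenvalue, and (R3) forces $\kappa(1)/\delta$ to converge to it. Hence $|\kappa(0)|/\delta>c_1$, which proves the claim.

Let $\tilde\ell$ be a unit left eigenvector of $\mathsf M^+$ for $\kappa$, converging to $(\ell_0,\ell)$. From (7), $\ell_0=-\ell q$ and $\ell K=\tau\ell$. In particular $\ell\ne0$. If $\ell e_1$ were zero, the last $n-1$ entries of $\ell K$ would vanish, forcing $\ell=0$. Since $q=Ke_1$, we conclude that

$$\ell q=\tau\,\ell e_1\neq0.\tag{8}$$

*Step 3: the hyperplane $S^+$.* The matrices $\mathsf M^+-\kappa$ are bounded, with spectrum in the closed left half-plane. Schur triangularization gives $|e^{t(\mathsf M^+-\kappa)}|\le C(1+t)^n$ for $t\ge0$. On $X\ge0$, consider the equation for a row vector

$$m(X)=\tilde\ell+\int_X^\infty m(t)\,(\mathsf M(t)-\mathsf M^+)\,e^{(t-X)(\mathsf M^+-\kappa)}\,dt.$$

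Its kernel is bounded by the fixed integrable function $C(1+t)^ne^{-t/C_0}$. The Volterra series therefore converges uniformly. By dominated convergence, $m$ tends along the sequence to the solution $m_\infty$ of the limiting equation.

The row $e^{-\kappa X}m(X)$ is a nonzero decaying solution of the adjoint system, so $S^+=\ker m(0)$. The limit $m_\infty$ solves the adjoint of (6) and tends to $(\ell_0,\ell)$ at $+\infty$. Thus $m_\infty y_-$ is constant, and by (8),

$$m_\infty(0)\,y_-(0)=-4\,\ell q\ne0.$$

Hence $\angle$ has a positive limit in the coordinates $(u,p)$. This is the required contradiction. ∎

## 4. Reduction of system (1)

### 4.1 The sonic state

Normalize $r\cdot A^0r=1$. Since $c$ is the smallest speed and is simple, we can complete $r$ to a basis $r,r_2,\dots,r_n$ of $E$ with

$$r\cdot A^0r_j=0,\qquad r_j\cdot A^1r_k=\delta_{jk}.$$

Write $A(\eta)$ for $A((0,\eta))$. Our choice of frame gives $\Pi A^1r=0$ and $r\cdot A(\eta)r=0$. Set $b_j(\eta)=r_j\cdot A(\eta)r$. Second-order perturbation theory gives

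$$c(0,(1,\eta))=-|b(\eta)|^2+O(|\eta|^3).\tag{9}$$

So $b$ is injective by (H3).

Let $\chi=L^{-1}A^1r\in E^\perp$ and $\mu=\chi\cdot L\chi+r\cdot B^{11}r$. If $\mu=0$, then $A^1r=Pr=Lr=0$, contradicting (H2). Thus $\mu>0$. After a common rescaling of space and time, we take $\mu=1$.

At $\varepsilon=0$ and $\zeta=0$, system (2) is

$$A^1v'-B^{11}v''+Lv=0.\tag{10}$$

By (H2), its matrix $\mathbb A_0$ has no nonzero imaginary eigenvalue. The centre space therefore consists of the polynomial solutions $v=\sum_{j\le k}v_jx^j/j!$.

The top coefficient of (10) gives $v_k\in E$. If $k\ge1$, the next gives $v_k=tr$ and $(I-\Pi)v_{k-1}=-t\chi$. If $k\ge2$, pairing the third with $r$ gives $\mu t=0$. Hence the polynomial solutions are exactly

$$v=e+t(xr-\chi),\qquad e\in E\otimes\mathbb C,\quad t\in\mathbb C.\tag{11}$$

Define

$$u=r\cdot A^0\Pi v,\qquad F_1=r\cdot\psi,\qquad G_j=r_j\cdot\psi.$$

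On the solutions (11) we have $F_1=-t$, and

$$u'=-F_1,\qquad v=ur+\sum_jG_jr_j+O(|F_1|),\qquad v'=-F_1r.\tag{12}$$

In particular, $Y=(u,F_1,G)$ is a coordinate system on the centre space.

### 4.2 The profile

We follow the centre manifold construction of [MP]. Put

$$\Psi=(\Phi^1-\sigma\Phi^0)(w)-(\Phi^1-\sigma\Phi^0)(0)-B^{11}(w)w'.$$

By (H4), the profile equation $\Psi'=Q(w)$ is an ODE for $(\Psi,Pw)$. Restrict it to the invariant subspace $\Pi\Psi=0$. By (11), its centre manifold for small $\sigma$ is a curve, parametrized by $z=r\cdot A^0\Pi w$, with flow $z'=H(z,\sigma)$. We may take it of any finite smoothness. It contains all small bounded solutions, including $w=0$.

Write $O_k=O(|z|(|z|+|\sigma|)^{k-1})$. On this curve,

$$w=zr+O_2,\qquad H=O_2,\qquad \Psi'=HA^1r+O_3.$$

Since $Q|_E=0$, we also have $Q(w)=-Lw+O_3$. Hence $(I-\Pi)w=-H\chi+O_3$. Using $\gamma=r\cdot d^2\Phi^1(0)(r,r)$ and $\mu=1$, the identity $r\cdot\Psi=0$ becomes

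$$H=-\sigma z+\tfrac12\gamma z^2+O_3.$$

For $\sigma=-\varepsilon$, the zeros of $H$ are $z_-=0$ and $z_+=-2\varepsilon/\gamma+O(\varepsilon^2)$. Let $z_m$ be their midpoint. Along the connecting orbit,

$$z'=\tfrac12\gamma(z-z_-)(z-z_+)(1+O(\varepsilon)),\qquad z''/z'=\gamma(z-z_m)+O(\varepsilon^2).\tag{13}$$

Fix $z(0)=z_m$. Separation of variables in (13) gives

$$z''/z'=-\varepsilon\tanh(\varepsilon x/2)+O(\varepsilon^2),\qquad |z-z_\pm|\le C\varepsilon e^{-\varepsilon|x|/2}\quad(\pm x\ge0).\tag{14}$$

The end states $w_\pm$ lie in $E$ and satisfy

$$c(w_\pm,e_1)-\sigma=\mp\varepsilon+O(\varepsilon^2).\tag{15}$$

The profile and each of its derivatives are $O(\varepsilon)$.

### 4.3 Block diagonalization

The matrix $\mathbb A$ is a function of $(z,\varepsilon,\zeta)$. Write it in blocks according to the centre and hyperbolic spaces of $\mathbb A_0$. A graph $W_h=ZW_c$ is invariant when

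$$Z'=\mathbb A_{hc}+\mathbb A_{hh}Z-Z\mathbb A_{cc}-Z\mathbb A_{ch}Z.$$

Adjoin $z'=H$, $\varepsilon'=0$ and $\zeta'=0$. At the origin the linearization in $Z$ is hyperbolic, and the adjoined equations have zero linear part. The centre manifold theorem gives a $C^2$ solution $Z(z,\varepsilon,\zeta)$ vanishing at the origin. Exchanging the blocks gives an invariant graph $W_c=\tilde ZW_h$.

The near-identity matrix $\begin{pmatrix}I&\tilde Z\\Z&I\end{pmatrix}$ now decouples (2) for small $\varepsilon$ and $\rho$. This is the variable-coefficient form of the transformation in [FZ, Appendix].

The hyperbolic block is uniformly close to a constant hyperbolic matrix. It has no nonzero bounded solution, and its two decaying subspaces are complementary and uniformly transversal. On the centre block we use the coordinates $Y$. This gives $Y'=MY$, with $M$ of class $C^2$ in $(z,\varepsilon,\zeta)$.

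**Verification of (R1).** On the centre block, the expressions for $v$ and $Pv'$ in terms of $Y$ differ from those in (12) by $O((\varepsilon+\rho)|Y|)$. Pair the second equation of (2) with $r$ and $r_j$. Since $\Pi\,dQ=0$, we obtain the last two equations of (R1).

At $\zeta=0$, the function $v=\bar w'$ is a bounded solution, so it lies in the centre block. It has $Y=(z',0)$. Hence $M_{11}(x,0)=z''/z'$. Together with (12) and (14), this gives the first equation of (R1).

**Verification of (R2).** The last $n$ rows of $M$ vanish identically at $\zeta=0$. Their $z$-derivatives are therefore $O(\rho)$. Now use (14).

**Verification of (R3).** For every $\zeta\in\Omega$, the end matrices $\mathbb A^\pm$ have no imaginary eigenvalue $ik$. If $(k,\eta)\ne0$, this is (H2). Otherwise $\lambda\ne0$ and $\lambda A^0v=dQ\,v$ at $w_\pm$. Pairing with $v$ gives $(I-\Pi)v=0$, and then $v=0$.

By connectedness, it suffices to count eigenvalues at $\eta=0$ as $\lambda\downarrow0$, with $\varepsilon$ fixed. At $\zeta=0$, the matrix $M^\pm$ has one eigenvalue $\mp\varepsilon+O(\varepsilon^2)$ and a semisimple zero eigenvalue of multiplicity $n$. Its kernel consists of the constant solutions $v\in E\otimes\mathbb C$, for which $\Pi\psi=\Pi(A^1-\sigma A^0)(w_\pm)v$. Its left kernel is spanned by the components of $F$.

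For $\eta=0$ we have exactly $\Pi\psi'=-\lambda\Pi A^0v$. The small eigenvalues are therefore

$$-\frac{\lambda}{c_j(w_\pm)-\sigma}+o(\lambda),\qquad j=1,\dots,n,$$

where the $c_j$ are the characteristic speeds in direction $e_1$. For $j\ge2$ they have negative real part. By (15), the one with $j=1$ is stable at $w_-$ and unstable at $w_+$. Each end therefore has exactly one unstable eigenvalue, which is (R3).

It also follows that the decaying subspaces of (2) have complementary dimensions throughout $\Omega$. So $|D|$ is well defined.

## 5. Proof of Theorem 1

By §4.3, $|D|$ is comparable to $\angle$ in the coordinates $Y$. Proposition 4 gives the stated lower bound for $\rho\le\rho_0$, with $\rho_0$ independent of small $\varepsilon$. The following lemma excludes all other zeros.

**Lemma 5.** *For small $\varepsilon$, if (2) has a nonzero decaying solution with $\zeta\in\Omega$, then $|\zeta|\le C\sqrt\varepsilon$.*

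**Proof.** Such a solution decays exponentially, together with its derivatives. Write $\nabla=(\partial_x,i\eta)$ and $\|v\|_1^2=\|v\|^2+\|\nabla v\|^2$, with norms in $L^2(\mathbb R)$. Set

$$\mathcal D=\|P\nabla v\|_1+\|(I-\Pi)v\|_1,\qquad \mathcal N=|\lambda|\,\|v\|+\|v\|_1+\mathcal D.$$

The equation has the form

$$\lambda A^0(\bar w)v+\sum_jA_\sigma^j(\bar w)\nabla_jv-\sum_{j,k} B^{jk}(0)\nabla_j\nabla_kv+Lv=O(\varepsilon)v+P\,O(\varepsilon)\nabla v+P\,O(\varepsilon)P\nabla^2v,$$

where $A^j_\sigma=A^j-\sigma\delta_{j1}A^0$. The coefficients denoted $O(\varepsilon)$ also have $O(\varepsilon)$ derivatives.

Pair the equation with $v-\sum\nabla_j^2v$ and take real parts.

- The $\lambda$ term is at least $-C\varepsilon|\lambda|\,\|v\|\,\|v'\|$.
- The symmetric parts of $A^j_\sigma(\bar w)$ contribute $O(\varepsilon\|v\|_1^2)$.
- By (H1), the antisymmetric parts have the form $P\,O(\varepsilon)+O(\varepsilon)P$. After at most one integration by parts they contribute $O(\varepsilon\mathcal N^2)$, and so does the right side.
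- The $B$ and $L$ terms are bounded below by a positive multiple of $\mathcal D^2$.

Thus $\mathcal D\le C\sqrt\varepsilon\,\mathcal N$.

Next, for $\operatorname{Re}\lambda\ge0$, $\xi\in\mathbb R^d$ and $v\in\mathbb C^N$,

$$(|\lambda|+|\xi|)|v|\le C\big(|(\lambda A^0+iA(\xi))v|+|\xi||Pv|+|\xi||(I-\Pi)v|\big).$$

Indeed, both sides are homogeneous, and by (H1)–(H2) the right side has no zero on the compact set $|\lambda|+|\xi|=|v|=1$. Plancherel's theorem and the equation now give

$$|\lambda|\,\|v\|+\|\nabla v\|\le C(\mathcal D+\varepsilon\mathcal N)\le C\sqrt\varepsilon\,\mathcal N.$$

Hence $\mathcal N\le2\|v\|$ for small $\varepsilon$, and $(|\lambda|+|\eta|)\|v\|\le C\sqrt\varepsilon\|v\|$. ∎

Choose $\varepsilon_0$ with $C\sqrt{\varepsilon_0}<\rho_0$. Further parameters can be adjoined in both uses of the centre manifold theorem, so all constants are locally uniform in them. This proves Theorem 1. ∎

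## 6. Proof of Corollary 2

**(a)** Use the entropy variables $T^{-1}(\mathsf g-|\mathbf u|^2/2,\ \mathbf u,\ -1)$, centred at the upstream state, where $\mathsf g$ is the Gibbs energy. Take $\Pi=I$, and let $P$ project onto the last $d+1$ components. Then (H1) is the classical entropy symmetrization.

For a Fourier mode with $\xi\ne0$ and $\operatorname{Re}\lambda\ge0$, the energy identity forces the velocity and temperature perturbations to vanish. Since $p_\varrho>0$, the density perturbation vanishes too. This is (H2).

The smallest speed is $\mathbf u\cdot\xi-c_s|\xi|$, where $c_s>0$ is the sound speed. Its transverse Hessian is $-c_sI$, so (H3) holds. The matrix in (H4) is the scalar $c_sA^0_{11}\neq0$. Theorem 1 gives (E).

By [Z, Theorem 5.5] (see also [N, Theorem 1.10]), a gas-dynamical Lax profile that is locally unique up to translation and satisfies (E) has the stated nonlinear stability and decay. Local uniqueness follows from §4.2.

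**(b)** The main theorem of [GMWZ] gives this convergence whenever each planar shock tangent to the front has a viscous profile satisfying (E). By Galilean and rotational invariance, these are the profiles of (a). The threshold $\varepsilon_0$ is uniform on compact sets of upstream states.

**(c)** Let $\mathbf h$ be the magnetic field and $\nu>0$ the constant resistivity. Work in the rest frame of the upstream state, whose field is $\mathbf h_0$. Modify the conservative equations by adding

- $\mathbf h_0\operatorname{div}\mathbf h$ to the left side of the momentum equation;
- $\nu\nabla\operatorname{div}\mathbf h$ to the right side of the induction equation;
- $\nu\,\mathbf h_0\cdot\nabla\operatorname{div}\mathbf h$ to the right side of the energy equation.

The new system has the form (1) and agrees with the original when $\operatorname{div}\mathbf h=0$. Its linearization at the upstream state is the usual symmetric form of magnetohydrodynamics, with diffusion $\nu\Delta\mathbf h$. In entropy variables, (H1) and (H4) follow as in (a).

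For (H2), note that $\operatorname{div}\mathbf h$ solves the heat equation. A mode with $\xi\ne0$ and $\operatorname{Re}\lambda\ge0$ is therefore divergence-free, and the energy identity excludes it as in (a).

Suppose the Hessian in (H3) were singular. By (9), $b(\eta)=0$ for some unit $\eta$. Then $r$ is an eigenvector for every direction in the plane spanned by $e_1$ and $\eta$. Near $e_1$, the fast speed on this plane is thus a real linear form $\tau(\xi)$. The magnetosonic relation

$$\tau^4=(\xi\cdot\xi)\big((c_s^2+|\mathbf v_A|^2)\tau^2-c_s^2(\mathbf v_A\cdot\xi)^2\big),\qquad \mathbf v_A=\mathbf h_0/\sqrt\varrho,$$

becomes a polynomial identity on the plane. Evaluating it at $\xi=e_1+i\eta$ gives $\tau(e_1)=0$, which is false.

So Theorem 1 applies to the modified system. Its bounded profile satisfies $-\sigma h_1'=\nu h_1''$, so $h_1$ is constant and the profile solves the original equations. Every divergence-free eigenmode of the original system is an eigenmode of the modified one, and hence vanishes.

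**(d)** In its main-field variables, Ruggeri's system satisfies (H1) with $P=0$ [R], and it satisfies (H2) by [F]. Its equilibrium system is the Euler system, which gives (H3).

For (H4), use the block matrices of [FZ, §§1–2], with all relaxation times multiplied by $\tau$. The Schur complement of the relaxation block in $A^1+c_sA^0$ is

$$A_{11}+c_sA^0_1-(c_s\tau)^{-1}A_{12}(A^0_2)^{-1}A_{21}.$$

The last term is semidefinite, and its kernel is the first coordinate axis. The $(1,1)$ entry of $A_{11}+c_sA_1^0$ is $c_s(A_1^0)_{11}>0$. The complement is therefore invertible for small $\tau$. ∎

## 7. Proof of Theorem 3

Write $\mathcal F=\mathcal M+(\mathcal M/\langle\omega\rangle)^{1/2}w$, with $w\in\mathcal H=L^2(\mathbb R^3)$. The Boltzmann equation becomes

$$A^0w_t+\sum_jA^j\partial_jw=-Lw+\Gamma(w,w),\qquad A^0=\langle\omega\rangle^{-1},\quad A^j=\omega_j\langle\omega\rangle^{-1}.$$

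We use the following standard facts [MZ, PoZ]. The operator $L$ is bounded and self-adjoint, has a five-dimensional kernel $E$, and is coercive on $E^\perp$. The symmetric bilinear map $\Gamma:\mathcal H\times\mathcal H\to E^\perp$ is bounded. The equilibrium system is the monatomic Euler system.

**Scope of the hypothesis.** Transverse Galilean shifts and scalings place any weak standing shock within $O(\varepsilon)$ of $\mathcal M$. By [MZ, PoZ], its profile satisfies the required bounds even with $\mathcal M^{-1}$ replaced by $\mathcal M^{-3/2}$ in the squared norm. The symmetry $\mathcal F\mapsto k^{-3}\mathcal F(x,\omega/k)$ multiplies temperatures by $k^2$. Taking $k=1+C\varepsilon$ with $C$ large raises both end temperatures above $T$ and preserves the $O(\varepsilon)$ bounds in $\|\cdot\|_{\mathcal M}$.

The eigenvalue equation is

$$A^1v'+Lv=R(x)v,\qquad R=2\Gamma(\bar w,\cdot)-\lambda A^0-iA(\eta).\tag{16}$$

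**Step 1: frequencies away from zero.** Let $\mathcal T=\lambda A^0+iA(\xi)+L$, with $\operatorname{Re}\lambda\ge0$. Coercivity gives $\|(I-\Pi)v\|^2\le C\|\mathcal Tv\|\|v\|$. For $(\lambda,\xi)\neq0$, the multiplication operator $\lambda A^0+iA(\xi)$ is injective. Since $E$ is finite-dimensional, homogeneity and compactness give

$$(|\lambda|+|\xi|)\|\Pi v\|\le C\|\mathcal Tv\|+C(1+|\lambda|+|\xi|)\|(I-\Pi)v\|.$$

The same bounds hold for the adjoint. Hence, for every $\rho_0>0$,

$$\|\mathcal T^{-1}\|\le C(\rho_0)\qquad\text{when }|\lambda|+|\xi|\ge\rho_0.\tag{17}$$

By Plancherel's theorem, an $L^2$ solution of (16) with $|\zeta|\ge\rho_0$ satisfies $\|v\|\le C(\rho_0)\varepsilon\|v\|$. It vanishes for small $\varepsilon$.

**Step 2: reduction to an ODE.** Since $A^1$ has no bounded inverse, we replace §4.3 by a reduction in weighted spaces, in the spirit of [PoZ, FaS].

Define $r,r_j,b,\chi$ as in §4.1. Here $\mu>0$ because $A^1$ is injective, and we again take $\mu=1$. Add a combination of the $r_j$ to $\chi$ to obtain $\tilde\chi$ with $\langle A^1\tilde\chi,r_j\rangle=0$. Set

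$$u=\langle A^1\tilde\chi,v\rangle,\qquad F_1=\langle A^1r,v\rangle,\qquad G_j=\langle A^1r_j,v\rangle.$$

The polynomial solutions of $A^1v'+Lv=0$ are still (11), and (12) holds in these coordinates. Equation (16) implies exactly

$$u'=-F_1+\langle\tilde\chi,Rv\rangle,\qquad F_1'=\langle r,Rv\rangle,\qquad G_j'=\langle r_j,Rv\rangle.\tag{18}$$

By (17) and the analytic Fredholm theorem, there is $\theta>0$ such that $(\kappa A^1+L)^{-1}$ is meromorphic near the strip $|\operatorname{Re}\kappa|\le2\theta$. Its only pole there is $0$, and it is bounded away from that pole. For $\vartheta\in\{\theta,2\theta\}$, put $\mathcal X_\vartheta=e^{\vartheta\langle x\rangle}H^1(\mathbb R;\mathcal H)$.

We claim that, for $k\in\mathcal X_\vartheta$, the problem

$$A^1v'+Lv=k,\qquad Y(0)=Y_0$$

has a unique solution $v=JY_0+Sk$ in $\mathcal X_\vartheta$, with $J$ and $S$ bounded.

Let $\varphi$ be a smooth cutoff equal to $0$ for $x\le0$ and $1$ for $x\ge1$. For existence, solve with sources $\varphi k$ and $(1-\varphi)k$ by Laplace transform on $\operatorname{Re}\kappa=\vartheta$ and $-\vartheta$ respectively. Then add a polynomial solution to adjust $Y(0)$.

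For uniqueness, let $v$ solve the homogeneous equation. Both $\varphi v$ and $(\varphi-1)v$ solve the equation with the compactly supported source $\varphi'A^1v$. They are therefore inverse Laplace transforms of the same function on the two lines. Their difference $v$ is the residue at $0$, hence a polynomial, and is determined by $Y(0)$. This proves the claim.

Consequently, if $\|R\|_{C_b^1}$ is small, the solutions of (16) in $\mathcal X_\vartheta$ are exactly $(I-SR)^{-1}JY_0$. The same argument works with $L^2$ in place of $H^1$, so every $L^2$ solution is among them.

Let $V[R]Y_0$ be the value of this solution at $0$. By translation,

$$v(x)=V(x)Y(x),\qquad V(x)=V[R(x+\cdot)].$$

The operator $V(x)$ is continuous in $x$, because it is determined by a basis of continuous solutions. Apply the resolvent identity, regarding $R-\tilde R$ as a map $\mathcal X_\theta\to\mathcal X_{2\theta}$. This gives

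$$\|V[R]-V[\tilde R]\|\le C\sup_xe^{-\theta|x|}\big(\|R-\tilde R\|+\|R'-\tilde R'\|\big).\tag{19}$$

In particular, $V(x)=V[0]+O(\varepsilon+\rho)$.

Substituting into (18) gives an ODE $Y'=MY$ whose solutions correspond bijectively to those of (16) in $\mathcal X_\theta$. By (12) and $\Pi\Gamma=0$, it satisfies (R1), except that the leading coefficient of $u$ in the first equation is

$$M_{11}(x,0)=2\langle\chi,\Gamma(\bar w(x),r)\rangle+O(\varepsilon^2).\tag{20}$$

**Step 3: the profile.** The Maxwellians near $\mathcal M$ correspond to $w=e+L^{-1}\Gamma(e,e)+O(|e|^3)$ with $e\in E$. The $r$-component of their Euler flux is $\langle\chi,\Gamma(e,e)\rangle+O(|e|^3)$. Hence

$$d_wc(0,e_1)\,e=2\langle\chi,\Gamma(e,r)\rangle.\tag{21}$$

In particular $\gamma=2\langle\chi,\Gamma(r,r)\rangle$, which is nonzero by genuine nonlinearity.

Let $z=\langle A^1\tilde\chi,\bar w\rangle$. The function $\bar w'$ solves (16) at $\zeta=0$, with $Y=(z',0)$. Thus $z'$ never vanishes, $z''/z'=M_{11}(x,0)$, and $\bar w'=z'(r+O(\varepsilon))$. It follows that $|z_+-z_-|\asymp\varepsilon$. By (20), there is a constant $a_0$ with

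$$z''/z'=a_0+\gamma z+O(\varepsilon^2).$$

Integrate this with respect to $z$, using $z'(\pm\infty)=0$. Integration over the whole interval gives $a_0=-\gamma z_m+O(\varepsilon^2)$. Integration from the nearer endpoint then gives (13).

Replace $\varepsilon$ by the comparable positive number $\frac12\gamma(z_--z_+)$, and centre the profile. We obtain (14), which completes (R1). Formula (15), with $\sigma=0$, follows from (20) and (21). Moreover,

$$\|\bar w-w_\pm\|+\|\bar w'\|\le C\varepsilon e^{-\varepsilon|x|/2}\qquad(\pm x\ge0).$$

Together with (18), (19) and $\Pi\Gamma=0$, this gives (R2).

**Step 4: the end states.** An imaginary eigenvalue $ik$ of $M^\pm$ gives a Fourier mode $f\neq0$ of the Boltzmann equation linearized at $\mathcal M_\pm$, with $\|f\|_{\mathcal M}<\infty$. The temperature assumption implies $\mathcal M\le C\mathcal M_\pm$, so $\|f\|_{\mathcal M_\pm}<\infty$.

Pair the equation with $\bar f/\mathcal M_\pm$. Since $\operatorname{Re}\lambda\ge0$, the linearized $H$-theorem puts $f$ in the kernel of the linearized collision operator. Then $(\lambda+i(k,\eta)\cdot\omega)f=0$, which is impossible for $\zeta\in\Omega$.

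The eigenvalue count of §4.3 now applies, with the tangent space to the Maxwellians at $\mathcal M_\pm$ in place of $E$. This proves (R3).

By Proposition 4, an $L^2$ solution with $|\zeta|\le\rho_0$ has $Y=0$, and hence $v=VY=0$. Step 1 covers all other frequencies. ∎
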